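\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[totalwidth=450pt, totalheight=650pt]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Db}{\overline{D}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\mx}[1]{[\![\,#1\,]\!]}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\Av}{Av}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
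\numberwithin{equation}{section}

\begin{document}

\title{Multi-parameter Radon transforms without the algebraic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stein and Street proved $L^p$ bounds for multi-parameter singular and maximal Radon transforms along a $C^\infty$ map $\gamma_t(x)$ under two hypotheses: a finite type condition and an algebraic condition. We show that a finite type condition alone, in a pointwise form, gives the maximal theorem for all $p>1$. Under the same condition, a pointwise form of the algebraic condition is necessary and sufficient for the singular Radon transform to be bounded for every product kernel. These statements were known for real analytic $\gamma$. We also determine the Denjoy--Carleman classes in which the finite type hypothesis can be omitted: they are exactly the quasi-analytic ones.
\end{abstract}

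\section{Introduction}
This paper concerns the operators
\begin{equation*}
Tf(x)=\psi(x)\int f(\gamma_t(x))K(t)\,dt,\qquad
\sM f(x)=|\psi(x)|\sup_{\delta\in(0,1]^\nu}\int_{|t|_\infty<a}|f(\gamma_{\delta t}(x))|\,dt.
\end{equation*}
The map $\gamma_t(x)$ is $C^\infty$ near $(0,0)\in\R^N\times\R^n$, with $\gamma_0(x)\equiv x$. We fix a splitting $\R^N=\R^{N_1}\times\cdots\times\R^{N_\nu}$ and put $\delta t=(\delta_1t_1,\ldots,\delta_\nu t_\nu)$. The distribution $K$ is a product kernel for this splitting (\cite{NRS}, \cite[Section 3]{SS11}), and $\psi\in C_0^\infty(\R^n)$. The number $a>0$ is small, and $K$ and $\psi$ are supported near the origin.

The main theorem of Stein and Street \cite[Theorem 1.1]{SS11} bounds $T$ and $\sM$ on $L^p$ ($1<p<\infty$) under a ``finite type'' condition and an ``algebraic'' condition. Our goal is to find out how far each condition can be dispensed with. For $\sM$, we remove the algebraic condition. The best one could then hope for is that $\sM$ is bounded with no hypothesis at all. We prove this for quasi-analytic $\gamma$, and disprove it in every Denjoy--Carleman class which is not quasi-analytic.

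\subsection{Statement of main results}
Following \cite{SS11}, attach to $\gamma$ the vector field
\begin{equation*}
W(t,x)=\frac{d}{d\epsilon}\Big|_{\epsilon=1}\gamma_{\epsilon t}\circ\gamma_t^{-1}(x),\qquad W(t)\sim\sum_{|\alpha|>0}t^\alpha X_\alpha .
\end{equation*}
The Taylor coefficient $X_\alpha$ has formal degree $\deg\alpha=(|\alpha_1|,\ldots,|\alpha_\nu|)\in\N^\nu$, and degrees add under commutators. The index $\alpha$ is a \emph{pure power} if exactly one component of $\deg\alpha$ is non-zero. We use three sets of vector fields with degrees:
\begin{itemize}
\item $\sL$ consists of the $X_\alpha$ and their iterated commutators.
\item $\sL_P\subseteq\sL$ consists of those formed from pure powers only.
\item $\sW$ consists of the $t$-dependent fields $\ad(X_{\alpha^1})\cdots\ad(X_{\alpha^r})\partial_t^\beta W(t)$, where $r\geq0$ and $\beta\in\N^N$. Such a field has degree $\deg(\alpha^1+\cdots+\alpha^r+\beta)$.
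\end{itemize}

\begin{defn}
A finite list $(X_1,d_1),\ldots,(X_q,d_q)$ \emph{dominates} $\gamma$ if there is a neighborhood of $(t,x)=(0,0)$ on which every $(X,d)\in\sW$ satisfies
\begin{equation}\label{EqnDom}
|\delta^dX(\delta t,x)\cdot\xi|\leq C_X\sum_{i=1}^q|\delta^{d_i}X_i(x)\cdot\xi|,\qquad \delta\in[0,1]^\nu,\ \xi\in\R^n.
\end{equation}
\end{defn}

In other words, $\delta^dX(\delta t,x)$ is a linear combination of the $\delta^{d_i}X_i(x)$ with bounded coefficients. No regularity is asked of the coefficients. Our two conditions are:
\begin{itemize}
\item[(F)] Some finite subset of $\sL$ dominates $\gamma$.
\item[(P)] Some finite subset of $\sL_P$ dominates $\gamma$.
\end{itemize}
Condition (F) is a finite type condition, and it does not distinguish between pure and non-pure powers. Condition (P) adds the algebraic requirement that the pure powers suffice.

\begin{thm}\label{ThmMain}
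Suppose $\gamma$ satisfies {\rm(F)}.
\begin{enumerate}[\rm(a)]
\item If $a$ and the support of $\psi$ are small enough, then $\sM$ is bounded on $L^p$ for $1<p\leq\infty$. Its norm is at most $C(p')^C$, where $p'=p/(p-1)$.
\item If {\rm(P)} holds, then $T$ is bounded on $L^p$ ($1<p<\infty$) whenever $K$ and $\psi$ have small enough support. If {\rm(P)} fails and $\psi(0)\neq0$, then for each $1<p<\infty$ there are product kernels of arbitrarily small support for which $T$ is unbounded on $L^p$.
\end{enumerate}
\end{thm}

The maps in \cite[Theorem 1.1]{SS11} are exponentials of finite sums. For these the conditions simplify.

\begin{prop}\label{PropExp}
Let $\gamma_t(x)=\exp(\sum t^\alpha\Xh_\alpha)x$, where the sum is finite. Suppose there are iterated commutators $(X_1,d_1),\ldots,(X_q,d_q)$ of the $(\Xh_\alpha,\deg\alpha)$ such that \eqref{EqnDom} holds, on a fixed neighborhood of $0$, for every iterated commutator $(X,d)$ of the $(\Xh_\alpha,\deg\alpha)$. Then {\rm(F)} holds. If the $X_i$ are formed from pure powers, then {\rm(P)} holds.
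\end{prop}

Here the $\Xh_\alpha$ count as commutators of length one. The two hypotheses of \cite[Theorem 1.1]{SS11} together say that each such $(X,d)$ is a $C^\infty$ linear combination of those members of a fixed finite list of pure commutators which have degree $\leq d$. They therefore imply (P), and Theorem \ref{ThmMain} contains that theorem.

\begin{rmk}
Let $A,B,C$ be any $C^\infty$ vector fields satisfying H\"ormander's condition, and let
\begin{equation*}
\gamma_{t_1,t_2}(x)=\exp(t_1t_2A+t_1^2t_2B+t_1t_2^2C)x.
\end{equation*}
Commutators of length $r$ have degree at least $(r,r)$, so (F) holds and $\sM$ is bounded. There are no pure powers, so (P) fails.
\end{rmk}

Next we ask when (F) itself can be omitted. Let $M=(M_k)$ be an increasing, logarithmically convex sequence with $M_0=1$ and $M_{k+1}\leq C^{k+1}M_k$. The Denjoy--Carleman class $C^M$ consists of the functions which locally satisfy $|\partial^\alpha f|\leq CA^{|\alpha|}|\alpha|!M_{|\alpha|}$ for some $C$ and $A$. It is quasi-analytic precisely when $\sum_kM_k/((k+1)M_{k+1})=\infty$.

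\begin{thm}\label{ThmQA}
\begin{enumerate}[\rm(a)]
\item If $C^M$ is quasi-analytic, then every $\gamma$ of class $C^M$ satisfies {\rm(F)}. Hence $\sM$ is bounded on $L^p$ ($1<p\leq\infty$) for every $\nu$, and $T$ is bounded on $L^p$ ($1<p<\infty$) when $\nu=1$.
\item If $C^M$ is not quasi-analytic, there are vector fields $X_1,X_2$ of class $C^M$ on $\R^3$ with the following property. For $\gamma_t=\exp(tX_1+t^2X_2)$, $t\in\R$, neither $\sM$ nor $T$ is bounded on $L^p$ for any $1<p<\infty$. Here $a>0$ is arbitrary, $\psi(0)\neq0$, and $K(t)=\mathrm{p.v.}\,1/t$ near $0$.
\end{enumerate}
\end{thm}

\begin{rmk}
The single-parameter theory under H\"ormander's condition is due to Christ, Nagel, Stein, and Wainger \cite{CNSW}. The theorems announced in \cite{SS11} are proved in \cite{Str12,SS13}. For product dilations, their hypothesis is (P) with smooth, rather than bounded, coefficients. The first half of Theorem \ref{ThmMain}(b) is their result combined with Lemma \ref{LemCoef} below.

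For real analytic $\gamma$, the boundedness of $\sM$ was proved by Stein and Street \cite{SS12}, extending work of Bourgain \cite{Bou} and Christ \cite{Chr92}. That proof uses a preparation theorem to reach a finer grading in which all the generators are pure and the finite type condition still holds. This is not available under (F), because a subfamily of a finite type family of $C^\infty$ vector fields need not be of finite type. The necessity of (P) for real analytic $\gamma$ is due to Zhang \cite{Zha22}. These papers also allow more general dilations, which we do not discuss.
\end{rmk}

\begin{rmk}
Several of our tools are borrowed. The scaling maps are Street's \cite{Str11}. Giving each monomial its own scale is an idea of Christ \cite{Chr92}. Gaining smoothness from high powers of $SS^*$ goes back to \cite{Chr85,RS,CNSW}. For necessity we follow the strategy of \cite{Zha22}, which is to rescale until one meets the counterexample of Nagel and Wainger \cite{NW}. The main new point is in Sections \ref{SecAux} and \ref{SecL2}. At each fixed resolution we replace $\gamma$ by an approximate action of a free nilpotent group, and we then freeze the scales one at a time.
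\end{rmk}

\begin{rmk}
We do not claim that (F) is necessary for an individual $\gamma$. See \cite{CCVWW,Zha26} for special curves in the plane which can be treated without finite type. Nor do we prove a weak type estimate at $p=1$.
\end{rmk}

\section{When $\gamma$ is quasi-analytic}
In this section $C^M$ is quasi-analytic. The class is closed under differentiation, composition, and taking inverse maps. We use resolution of singularities in the following form \cite[Section 5]{BM}. If $g\in C^M$ does not vanish identically near $z$, there is a proper $C^M$ map $\varpi$ from a $C^M$ manifold onto a neighborhood of $z$ such that, in suitable coordinates centered at any point, $g\circ\varpi$ is a monomial times a non-vanishing function.

\begin{lemma}\label{LemNoeth}
Let $\mathcal G$ be a family of real $C^M$ functions on an open set, and let $E$ be a compact subset of that set. There are $g_1,\ldots,g_r\in\mathcal G$ and a neighborhood of $E$ on which $|g|\leq C_g\sum|g_i|$ for all $g\in\mathcal G$.
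\end{lemma}
\begin{proof}
By compactness we may take $E=\{z\}$. The ring of formal power series is Noetherian. So we may choose $g_1,\ldots,g_r$ whose Taylor series at $z$ generate an ideal containing the Taylor series of every $g\in\mathcal G$. If this ideal is zero, every $g$ vanishes on a fixed ball about $z$. Otherwise, resolve $\sum g_i^2$.

Near a point of $\varpi^{-1}(z)$ we have $\sum(g_i\circ\varpi)^2\approx y^{2\beta}$ on a coordinate cube centered at $y=0$. The Taylor series at $0$ of each $g_i\circ\varpi$, and hence of each $g\circ\varpi$, is divisible by $y^\beta$. Thus for $l<\beta_k$ the restriction of $\partial_k^l(g\circ\varpi)$ to $\{y_k=0\}$ has zero Taylor series at $0$. By quasi-analyticity it vanishes on that whole slice of the cube. It follows that $|g\circ\varpi|\leq C_g|y^\beta|$ on the concentric half cube, which does not depend on $g$. As $\varpi$ is proper, finitely many half cubes cover the preimage of a neighborhood of $z$.
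\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmQA}(a)]
Apply the lemma to the functions $\delta^dX(\delta t,x)\cdot\xi$ of $(\delta,t,x,\xi)$, where $(X,d)\in\sW$, with $E=[0,1]^\nu\times\{0\}\times\{0\}\times S^{n-1}$. This family is closed under $\partial_t$. Hence $|\nabla_t\sum g_i^2|\lesssim\sum g_i^2$, and by Gronwall's inequality $\sum g_i^2$ is comparable to its value at $t=0$. At $t=0$ each member of $\sW$ is zero or a constant multiple of a member of $\sL$ of the same degree. This gives (F). The remaining assertions follow from Theorem \ref{ThmMain}, since $\sL=\sL_P$ when $\nu=1$.
\end{proof}

\section{Bounded coefficients and scaling}
We first show that bounded coefficients can always be replaced by smooth ones. A Carnot--Carath\'eodory ball of $Z_1,\ldots,Z_q$ is the set of points reached in unit time from a given center along paths $x'=\sum a_iZ_i(x)$, with the $a_i$ measurable and of a given size.

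\begin{lemma}\label{LemCoef}
Let $Z_1,\ldots,Z_q$ be smooth vector fields on an open set in $\R^n$. Let $\sV$ be a set of smooth vector fields, possibly depending on $t$, which contains the $Z_i$ and is closed under $\partial_t$ and the $\ad(Z_i)$. Suppose
\begin{equation*}
|A(t,x)\cdot\xi|\leq C_A\sum_i|Z_i(x)\cdot\xi|,\qquad A\in\sV.
\end{equation*}
Then each $A\in\sV$ can be written as $\sum c_iZ_i$, where all the derivatives $\partial_t^\beta Z_{k_1}\cdots Z_{k_r}c_i$ exist, are continuous on each Carnot--Carath\'eodory ball, and are bounded in terms of finitely many of the constants $C_B$.
\end{lemma}
\begin{proof}
Let $\Gamma=\sum Z_iZ_i^{\top}$. Along a path $x'=\sum a_iZ_i$, transport a covector by $\xi'=-\sum a_i(DZ_i)^\top\xi$. Then $(Z_k\cdot\xi)'=\sum a_i[Z_i,Z_k]\cdot\xi$. By Gronwall's inequality this transport preserves $\ker\Gamma$. So $\Gamma$ has constant rank on each ball. Its Moore--Penrose inverse $\Gamma^+$ is therefore continuous on each ball, and smooth along integral curves of the $Z_i$.

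Members of $\sV$ take values in the range of $\Gamma$. Put $(A,B)=A\cdot\Gamma^+B$. Then $A=\sum_i(A,Z_i)Z_i$ and $|(A,B)|\lesssim C_AC_B$. If $A=\Gamma v$ and $B=\Gamma w$ depend smoothly on a parameter, then
$(v\cdot\Gamma w)'=A'\cdot w+v\cdot B'-v\cdot\Gamma'w$.
Apply this to the pull backs of $A$, $B$, and the $Z_i$ under the flow of $Z=Z_k$. The result is
\begin{equation*}
Z(A,B)=([Z,A],B)+(A,[Z,B])-\sum_i\Big\{(A,[Z,Z_i])(Z_i,B)+(A,Z_i)([Z,Z_i],B)\Big\}.
\end{equation*}
Thus the algebra generated by the functions $(A,B)$ is closed under the $Z_k$. It is clearly closed under $\partial_t$. Take $c_i=(A,Z_i)$.
\end{proof}

A family of functions, maps, or vector fields is \emph{uniformly smooth} if it is bounded in $C^k$ for every $k$. For diffeomorphisms we require the same of the inverses.

\begin{thm}[{\cite[Theorem 4.1]{Str11}}]\label{ThmFrob}
Suppose the conclusion of Lemma \ref{LemCoef} holds for each $A=[Z_i,Z_k]$, and let $x$ lie in a fixed compact set. Let $n_0$ be the rank of the matrix $(Z_1(x),\ldots,Z_q(x))$, and let $Z_I$ be the columns of a largest $n_0\times n_0$ minor. Put $\Phi(u)=\exp(u\cdot Z_I)x$. There is $\eta\approx1$ such that on $\{u\in\R^{n_0}:|u|<\eta\}$:
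\begin{itemize}
\item $\Phi$ is an injective immersion, and the $Z_i$ are tangent to its image.
\item The pull backs of the $Z_i$ are uniformly smooth, and those of $Z_I$ have determinant $\approx1$.
\item If $n_0=n$, then $|\det d\Phi(u)|\approx|\det d\Phi(0)|$.
\end{itemize}
The constants depend only on the compact set and on upper bounds for the $C^k$ norms of the $Z_i$ and for the derivatives of the coefficients along the $Z_i$.
\end{thm}

In the setting of Lemma \ref{LemCoef}, it follows that every $A\in\sV$ pulls back to a uniformly smooth vector field. We say that it is uniformly smooth \emph{in the chart}.

We shall also expand families of maps as products of flows. Order the multi-indices so that $|\alpha|$ is non-decreasing, and write $e^Yf=f\circ\exp Y$. If $\theta_t$ is smooth and $\theta_0$ is the identity, there are unique vector fields $Y_\alpha$ such that, for every $L$ and every smooth $f$,
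\begin{equation}\label{EqnProd}
f\circ\theta_t=\prod_{0<|\alpha|\leq L}e^{t^\alpha Y_\alpha}f+O(|t|^{L+1}).
\end{equation}
Indeed, once the two sides agree to order $L-1$, the terms of order $L$ in their quotient define the $Y_\alpha$ with $|\alpha|=L$. The construction commutes with pull backs and with dilations of $t$. When $\theta=\gamma$, the Campbell--Hausdorff formula shows that $X_\alpha-|\alpha|Y_\alpha$ is a universal linear combination of commutators of the $Y_\beta$, $|\beta|<|\alpha|$, whose indices sum to $\alpha$. So the commutators of a given degree span the same real vector space whether they are formed from the $X_\alpha$ or from the $Y_\alpha$. The same is true of the pure commutators, and the same is true with the $\Xh_\alpha$ of Proposition \ref{PropExp} in place of the $Y_\alpha$.

\begin{proof}[Proof of Proposition \ref{PropExp}]
Apply Lemma \ref{LemCoef} and Theorem \ref{ThmFrob} with $Z_i=\delta^{d_i}X_i$, taking for $\sV$ all the commutators of the $\delta^{\deg\alpha}\Xh_\alpha$. In the chart these fields are uniformly smooth. Hence so is $\gamma_{\delta t}$, for $t$ and $u$ in fixed small balls, and so is $\delta^dX(\delta t)$ for each $(X,d)\in\sW$. Evaluating at $u=0$ gives \eqref{EqnDom}. Finally, express each $X_i$ as a linear combination of members of $\sL$ (or $\sL_P$) of degree $d_i$.
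\end{proof}

From here through Section \ref{SecT} we assume (F) and fix a dominating list. Put $Z_i=\delta^{d_i}X_i$, and let $\sV$ be generated from the $Z_i$ and $W(\delta t)$ by $\partial_t$ and the $\ad(Z_i)$. By the Jacobi identity, each member of $\sV$ is a fixed linear combination of fields $\delta^dX(\delta t)$ and $\delta^dX(0)$ with $(X,d)\in\sW$. So Lemma \ref{LemCoef} applies uniformly in $\delta$. We obtain charts $\Phi=\Phi_{x,\delta}$ for $x$ in a compact neighborhood $\Omega$ of $0$, with $I$ chosen measurably in $x$. After decreasing $\eta$, they have three further properties.

First, $\gamma_{\delta t}$ is a uniformly smooth family of diffeomorphisms in the chart for $|t|<\eta$. This is because $\omega(\epsilon)=\gamma_{\epsilon\delta t}(x)$ solves $\omega'=\epsilon^{-1}W(\epsilon\delta t,\omega)$, and $W(0)=0$.

Second, if the components of $\delta$ and $\delta'$ agree to within a factor of $2$, then $\Phi_{x,\delta}^{-1}\circ\Phi_{x,\delta'}$ is a uniformly smooth diffeomorphism near $0$. Indeed, this map and its inverse are both exponentials of uniformly smooth vector fields.

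Third, the map which sends $v$ to the successive flow of $x$ along the fields of $Z_I$, for times $v_1,\ldots,v_{n_0}$, is uniformly smooth in the chart, and its differential at $0$ is the identity. Writing $\Av$ for an average, we deduce
\begin{equation}\label{EqnStar}
\Av_{|u|<r}|f(\Phi_{x,\delta}(u))|\lesssim\sM_*f(x):=\sum_I\sM_{i_1}\cdots\sM_{i_{|I|}}|f|(x),\qquad 0<r\leq\eta.
\end{equation}
Here $I$ runs over the subsets of $\{1,\ldots,q\}$, and $\sM_i$ is the local Hardy--Littlewood maximal operator along the flow of $X_i$ (cut off away from $\Omega$). These flows have bounded Jacobians. So transference from $\R$ gives $\|\sM_*\|_{L^p\to L^p}\lesssim(p')^q$.

\section{Auxiliary operators}\label{SecAux}
We begin the proof of Theorem \ref{ThmMain}(a). Put
\begin{equation*}
s=\max_i|d_i|_1,\qquad L=(s+1)(n+1)+1,\qquad A_jf(x)=\Av_{|\tau|_\infty<a}f(\gamma_{2^{-j}\tau}(x)),\quad j\in\N^\nu.
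\end{equation*}
It suffices to bound $\sup_j|A_jf|$ in $L^p(\Omega)$, for $f\in C_0^\infty$, $1<p\leq2$, and $j$ in an arbitrary finite set. The constants $C,c>0$ below depend only on $\gamma$ and $a$, and may change from line to line.

\subsection{Decomposition by resolution}
For $m\geq m_0$, where $m_0$ is a large constant, set
\begin{equation*}
h=2^{-m},\qquad\delta_\mu=\min(1,2^{m-j_\mu}),\qquad Q_{j,m}f(x)=\int f(\Phi_{x,\delta}(h^Lu))\phi(u)\,du,
\end{equation*}
where $\phi$ is a smooth probability density on the unit ball of $\R^{n_0}$. Then
\begin{equation}\label{EqnTele}
A_jf=Q_{j,m_0}A_jf+\sum_{m\geq m_0}(Q_{j,m+1}-Q_{j,m})A_jf.
\end{equation}
The first term is $O(\sM_*f)$, by a change of variables in the chart and \eqref{EqnStar}.

Fix $m$, and write $D_j=Q_{j,m+1}-Q_{j,m}$. From now on ``the chart'' is $\Phi=\Phi_{x,\delta}$ with $\delta$ as above. By the second property of the charts,
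\begin{equation}\label{EqnD}
D_jf(x)=\int f(\Phi(h^Lu))\phi_{x,j}(u)\,du,\qquad\int\phi_{x,j}=0,
\end{equation}
where the $\phi_{x,j}$ are bounded in $C^1$ and supported in a fixed ball. We write $\Db_jf(x)$ for the average of $f\circ\Phi$ over $|u|<Ch^L$. This $C$ may also change from line to line.

Next fix the vector $(\min(j_\mu,m))_\mu$. There are at most $(m+1)^\nu$ choices. For each $\mu$ with $j_\mu<m$, tile the cube $|t_\mu|_\infty<2^{-j_\mu}a$ by translates of $|t_\mu|_\infty<ha$. This writes $A_j$ as an average of the operators
\begin{equation*}
f\mapsto\Av_{|\tau|_\infty<a}f(\gamma_{t_0+h\delta\tau}(x)).
\end{equation*}
The point $t_0$ ranges over a finite set which does not depend on $j$. It satisfies $|t_0|_\infty\leq a$ and $\delta t_0=t_0$. Fix $t_0$, and put
\begin{equation*}
Uf=f\circ\gamma_{t_0},\qquad\theta_t=\gamma_{t_0+t}\circ\gamma_{t_0}^{-1},\qquad B_jf=\Av_{|\tau|_\infty<a}f\circ\theta_{h\delta\tau}.
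\end{equation*}
The operator above is $UB_j$. For a family of operators $S=(S_j)$, and a finite set $\sJ$ of indices consistent with our choices, define
\begin{equation*}
\mx{S}_{p,\sJ}=\sup_{\|f\|_p\leq1}\Big\|\sup_{j\in\sJ}|D_jUS_jf|\Big\|_{L^p(\Omega)}.
\end{equation*}
We omit $\sJ$ when an estimate holds for every such set. Our task is to estimate $\mx{B}_p$.

\subsection{An approximate action of a nilpotent group}
Let $\sA=\{\alpha:0<|\alpha|\leq L\}$, and let $Y_\alpha$ ($\alpha\in\sA$) be the vector fields in \eqref{EqnProd} for $\theta$. Multiply them by a fixed cutoff which is $1$ on the images of the charts. They do not depend on $j$, and they are bounded in $C_0^\infty(\R^n)$ as $t_0$ varies. Since $\delta t_0=t_0$, the family $\theta_{\delta t}$ is uniformly smooth in the chart, and hence so are the $\delta^{\deg\alpha}Y_\alpha$. Put
\begin{equation*}
\lambda_\alpha=\lambda_\alpha(j)=(h\delta)^{\deg\alpha}.
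\end{equation*}
This is a power of $2$, and in the chart $\lambda_\alpha Y_\alpha$ is $h$ times a uniformly smooth field. We only ever compose a bounded number of flows of this size. They stay inside the chart if $a$ is small and $m_0$ is large.

Let $G$ be the free nilpotent Lie group of step $L$ on generators $y_\alpha$ ($\alpha\in\sA$), with a homogeneous norm $|\cdot|$. For $E\subseteq\sA$, let $G_E$ be the connected subgroup generated by the $y_\alpha$ with $\alpha\in E$. By Chow's theorem and dilation (compare \cite[Lemma 1.40]{FS}),
\begin{equation}\label{EqnWord}
\text{each $g\in G_E$ is a product of $O(1)$ letters $\exp(by_\alpha)$, with $\alpha\in E$ and $|b|\lesssim|g|$.}
\end{equation}
Let $\sigma_E$ be the image of normalized Lebesgue measure on $|\tau|_\infty<a$ under
\begin{equation*}
w_E(\tau)=\prod_{\alpha\in E}\exp(\tau^\alpha y_\alpha).
\end{equation*}
For $g\in G$, regard $\log g$ as a Lie polynomial of degree $\leq L$. Substituting $\lambda_\alpha Y_\alpha$ for $y_\alpha$ gives a vector field $Y$, and we put $\pi_j(g)=e^Y$. For a measure $\mu$ on $G$, put $\pi_j(\mu)=\int\pi_j(g)\,d\mu(g)$, and abbreviate $\mx{\pi(\mu)}$ to $\mx{\mu}$. The point mass at $g$ is written $[g]$.

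\begin{lemma}\label{LemRep}
Let $g_1,\ldots,g_r$ be a bounded number of elements of a bounded subset of $G$. For $1<p\leq2$,
\begin{gather}
\Big\|\sup_j\Db_jU\pi_j(g_1)\cdots\pi_j(g_r)|f|\Big\|_{L^p(\Omega)}\lesssim(mp')^C\|f\|_p,\label{EqnShift}\\
\mx{\pi(g_1)\cdots\pi(g_r)-\pi(g_1\cdots g_r)}_p+\mx{B-\pi(\sigma_\sA)}_p\lesssim(mp')^Ch.\label{EqnRep}
\end{gather}
\end{lemma}
\begin{proof}
Let $\Theta$ and $\Theta'$ be uniformly smooth diffeomorphisms in the chart, close to the identity. If they differ by $O(h^L)$, a change of variables gives
\begin{equation}\label{EqnComp1}
\Db_jU(|f|\circ\Theta')\lesssim\Db_jU(|f|\circ\Theta).
\end{equation}
Suppose they differ by $O(h^{L+1})$ in $C^1$. Then the same change of variables alters $\phi_{x,j}$ in \eqref{EqnD} by $O(h)$, so
\begin{equation}\label{EqnComp2}
|D_jU(f\circ\Theta'-f\circ\Theta)|\lesssim h\,\Db_jU(|f|\circ\Theta).
\end{equation}
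By the Campbell--Hausdorff formula in the chart, the maps underlying $\pi_j(g_1)\cdots\pi_j(g_r)$ and $\pi_j(g_1\cdots g_r)$ differ by $O(h^{L+1})$ in $C^1$. By \eqref{EqnProd}, so do $\theta_{h\delta\tau}$ and the map underlying $\pi_j(w_\sA(\tau))$. Thus \eqref{EqnRep} follows from \eqref{EqnComp2} and \eqref{EqnShift}.

To prove \eqref{EqnShift}, use \eqref{EqnWord} to write $g_1\cdots g_r=\prod_{i=1}^R\exp(b_iy_{\alpha_i})$. By \eqref{EqnComp1} we may replace $\pi_j(g_1)\cdots\pi_j(g_r)$ by $\prod_ie^{(b_i+v_i)\lambda_{\alpha_i}Y_{\alpha_i}}$, for any $|v_i|\leq h^L$. Average over $v$ and use \eqref{EqnStar}. The supremum in \eqref{EqnShift} is then at most $C\sM_*UN_1\cdots N_Rf$, where
\begin{equation*}
N_if=\sup_{k\in\N}\Av_{|v|<h^L}e^{(b_i+v)2^{-k}Y_{\alpha_i}}|f|.
\end{equation*}
On $\R$, the maximal operator over the shifted intervals $2^{-k}[b-\epsilon,b+\epsilon]$ has weak $(1,1)$ norm $O(\log(2+|b|/\epsilon))$; see \cite[Chapter II, \S5.10]{Ste}. By interpolation and transference, $\|N_i\|_{L^p\to L^p}\lesssim mp'$.
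\end{proof}

We also need adjoints on $L^2(\R^n)$. For $g$ in a bounded set,
\begin{equation}\label{EqnAdj}
\pi_j(g)^*=J\,\pi_j(g^{-1}),\qquad\|J-1\|_{C^1(\R^n)}\lesssim h,
\end{equation}
where $J$ is a Jacobian.

\section{The $L^2$ estimate}\label{SecL2}
The heart of the maximal theorem is the following proposition.

\begin{prop}\label{PropL2}
Let $E\subseteq\sA$, and let $g\in G_E$ satisfy $|g|\lesssim h^{1/s}$. Put $\mu_{E,g}=\sigma_E*([g]-[1])$. Then
\begin{equation*}
\mx{\mu_{E,g}}_{2}\lesssim m^Ch^c.
\end{equation*}
\end{prop}

Call $\alpha$ \emph{frozen} on $\sJ$ if $\lambda_\alpha$ is constant on $\sJ$. If every $\alpha\in F$ is frozen and $g\in G_F$, then $\pi_j(g)=\pi(g)$ does not depend on $j\in\sJ$. We first treat the case where all of $E$ is frozen, and then show how to freeze one more index.

\begin{lemma}\label{LemFrozen}
If every $\alpha\in E$ is frozen on $\sJ$, and $g$ is as in Proposition \ref{PropL2}, then $\mx{\mu_{E,g}}_{2,\sJ}\lesssim m^Ch^c$.
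\end{lemma}
\begin{proof}
We may assume $E\neq\emptyset$. Write $\mu=\mu_{E,g}$, $\sigma=\sigma_E$, and $r=1+\dim G_E$. Let $\check\mu$ be the image of $\mu$ under inversion. We claim that, in total variation,
\begin{equation}\label{EqnTV}
\|(\mu*\check\mu)^{*r}\|\lesssim|g|^c.
\end{equation}
With $\kappa=2[1]-[g]-[g^{-1}]$, we have
$(\mu*\check\mu)^{*r}=\sigma*\kappa*(\check\sigma*\sigma*\kappa)^{*(r-1)}*\check\sigma$.
So it suffices to bound $\|\kappa*\rho\|$, where
\begin{equation*}
\rho=\check\sigma*\sigma*[g_1]*\cdots*\check\sigma*\sigma*[g_{r-1}],\qquad g_i\in\{1,g,g^{-1}\}.
\end{equation*}
The measure $\rho$ is the image of normalized Lebesgue measure on a cube under a polynomial map into $G_E$. The Taylor coefficients of $\log(w_E(\tau)^{-1}w_E(\tau'))$ generate the Lie algebra of $G_E$, since modulo commutators they include each $y_\alpha$ with $\alpha\in E$. By the equivalence of the curvature conditions $(\mathcal C_{\mathfrak g})$ and $(\mathcal C_J)$ in \cite[Theorem 8.8]{CNSW}, the product of $\dim G_E$ copies of this map has a non-zero Jacobian minor $P$ of full size. This is the case $g_1=\cdots=g_{r-1}=1$. By continuity, the corresponding polynomial $P$ has a coefficient bounded below for all small $g$.

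Cut off smoothly to the part of the cube where $|P|$ and the distance to the boundary both exceed $\epsilon$. By the sublevel set estimate for polynomials, this discards mass $O(\epsilon^{c})$. By integration by parts, the image of what remains has a gradient of total variation $O(\epsilon^{-2})$. Hence $\|\kappa*\rho\|\lesssim\epsilon^c+|g|\epsilon^{-2}$, and \eqref{EqnTV} follows.

Now $S=\pi(\mu)$ is a single operator, independent of $j\in\sJ$. By \eqref{EqnAdj}, Lemma \ref{LemRep}, and \eqref{EqnTV},
\begin{equation*}
\mx{(SS^*)^r}_{2,\sJ}\lesssim\mx{(\mu*\check\mu)^{*r}}_{2,\sJ}+m^Ch\lesssim m^Ch^c.
\end{equation*}
Let $\Pi$ be the spectral projection of $SS^*$ onto $[0,\epsilon^2]$. Then $S=\Pi S+(SS^*)^rS'$, where $\|\Pi S\|\leq\epsilon$ and $\|S'\|\leq\epsilon^{1-2r}$ on $L^2$. By \eqref{EqnStar}, $\mx{\mathrm{Id}}_2\lesssim1$. Therefore
\begin{equation*}
\mx{S}_{2,\sJ}\lesssim\epsilon+m^Ch^c\epsilon^{1-2r}.
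\end{equation*}
Take $\epsilon=h^{c/(2r)}$.
\end{proof}

\begin{lemma}\label{LemFreeze}
Suppose every member of $F$ is frozen on $\sJ$, and let $\alpha\in\sA$. Let
\begin{equation}\label{EqnForm}
\mu=\int[w(\omega)]*\big([\exp(b(\omega)y_\alpha)]-[1]\big)*[w'(\omega)]\,d\rho(\omega),
\end{equation}
where $w(\omega)\in G$, $w'(\omega)\in G_F$, and $b(\omega)\in\R$ are bounded, and $\rho$ is a signed measure with $\|\rho\|\leq2$. Put $\sJ_\lambda=\{j\in\sJ:\lambda_\alpha(j)=\lambda\}$. Then
\begin{equation*}
\mx{\mu}_{2,\sJ}\lesssim m^{1/2}\sup_\lambda\mx{\mu}_{2,\sJ_\lambda}+m^Ch.
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{EqnRep}, we may replace $\pi_j(\mu)$ on both sides by
\begin{equation*}
S_j=\int\pi_j(w)\big(e^{b\lambda_\alpha Y_\alpha}-\mathrm{Id}\big)\pi(w')\,d\rho.
\end{equation*}
Put $\mathcal N_\lambda(f)=\|\sup_{j\in\sJ_\lambda}|D_jUS_jf|\|_{L^2(\Omega)}$. It suffices to bound $(\sum_\lambda\mathcal N_\lambda(f)^2)^{1/2}$, where $\lambda$ runs over powers of $2$.

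Define $\sD$ from $L^2(\R^n)$ to $L^2(|\rho|;L^2(\R^n))$ by
\begin{equation*}
(\sD f)(\omega)=Y_\alpha\pi(w'(\omega))f,
\end{equation*}
with its maximal domain. It is closed and densely defined, and it does not depend on $j$. Use the spectral resolution of $|\sD|=(\sD^*\sD)^{1/2}$ to write $f=f_\lambda^-+f_\lambda^0+f_\lambda^+$, according to whether
\begin{equation*}
\lambda|\sD|<h,\qquad h\leq\lambda|\sD|\leq h^{-L-1},\qquad\text{or}\qquad\lambda|\sD|>h^{-L-1}.
\end{equation*}
Then $f_\lambda^+=\lambda\sD^*H_\lambda$, where $H_\lambda=\lambda^{-1}\sD|\sD|^{-2}f_\lambda^+$. Summing over $\lambda$ inside the spectral integral gives
\begin{equation}\label{EqnSpec}
\sum_\lambda\lambda^2\|\sD f_\lambda^-\|^2\lesssim h^2\|f\|^2,\qquad
\sum_\lambda\|f_\lambda^0\|^2\lesssim m\|f\|^2,\qquad
\sum_\lambda\|H_\lambda\|^2\lesssim h^{2L+2}\|f\|^2.
\end{equation}

For the middle part, $\mathcal N_\lambda(f_\lambda^0)\leq\mx{S}_{2,\sJ_\lambda}\|f_\lambda^0\|$.

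For the low part, use $\|(e^{b\lambda Y_\alpha}-\mathrm{Id})\varphi\|_2\lesssim\lambda\|Y_\alpha\varphi\|_2$, and apply \eqref{EqnShift} to $\pi_j(w)$. This gives $\mathcal N_\lambda(f_\lambda^-)\lesssim m^C\lambda\|\sD f_\lambda^-\|$.

For the high part, note that $S_j$ is an integral of products $\pi_j(g_1)\pi_j(g_2)\pi_j(g_3)$ against a measure of bounded mass. Also $\lambda\sD^*H=\int\pi(w')^*(\lambda Y_\alpha)^*H(\omega)\,d|\rho|$ when $H$ is a simple function with values in $C_0^\infty$, and such $H$ form a core for $\sD^*$. For $j\in\sJ_\lambda$, the field $\lambda Y_\alpha$ is uniformly smooth in the chart. By \eqref{EqnAdj} and one integration by parts in \eqref{EqnD},
\begin{equation*}
\big|D_jU\pi_j(g_1)\pi_j(g_2)\pi_j(g_3)\pi(w')^*(\lambda Y_\alpha)^*\varphi\big|
\lesssim h^{-L}\,\Db_jU\pi_j(g_1)\pi_j(g_2)\pi_j(g_3)\pi(w'^{-1})|\varphi|.
\end{equation*}
By \eqref{EqnShift}, $\mathcal N_\lambda(\lambda\sD^*H)\lesssim m^Ch^{-L}\|H\|$ on the core. Since $\mathcal N_\lambda$ is continuous on $L^2$, this holds for $H=H_\lambda$ too.

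The three estimates and \eqref{EqnSpec} prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropL2}]
Let $F$ be the set of indices frozen on $\sJ$. We use downward induction on $|F|$, for all $E$ and $g$ at once. The case $F=\sA$ is Lemma \ref{LemFrozen}.

Write $g$ as a word, as in \eqref{EqnWord}. Delete its unfrozen letters one at a time, always taking the rightmost. One deletion changes $g'\exp(by_\alpha)g''$ to $g'g''$, where $\alpha\notin F$ and $g''\in G_F$. So it changes $\mu_{E,g}$ by
\begin{equation*}
\sigma_E*[g']*\big([\exp(by_\alpha)]-[1]\big)*[g''],
\end{equation*}
which has the form \eqref{EqnForm}. All the words that occur lie in $G_E$ and have norm $O(h^{1/s})$. At the end we have an element $g_0\in G_{E\cap F}$.

Next delete the unfrozen indices from $E$ one at a time, always taking the one which is rightmost in $w_E(\tau)$. The letters to its right are frozen, and $g_0\in G_F$. So each deletion again changes the measure by one of the form \eqref{EqnForm}. At the end we have $\mu_{E\cap F,g_0}$, which is covered by Lemma \ref{LemFrozen}.

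Apply Lemma \ref{LemFreeze} to each of the $O(1)$ changes. Each change is a difference of two measures $\mu_{E',g'}$ with $g'\in G_{E'}$ and $|g'|\lesssim h^{1/s}$. On $\sJ_\lambda$ the set of frozen indices is strictly larger than $F$. So the inductive hypothesis bounds both measures on $\sJ_\lambda$, and the proof is complete.
\end{proof}

\section{Completion of the proof for $\sM$}
Let $z_1,\ldots,z_R$ be the iterated commutators of the $y_\alpha$ (including the $y_\alpha$ themselves) of weight at most $s$. Here the weight $k_i$ of $z_i$ is the sum of the $|\alpha|$ which occur in it. Let $V_i$ be the corresponding commutator of the $\delta^{\deg\alpha}Y_\alpha$.

The $V_i$ span the tangent space uniformly in the chart. Indeed, when $t_0=0$, each $\delta^{d_i}X_i$ is a fixed linear combination of them. In the chart they depend in a uniformly smooth way on $t_0$, so they still span uniformly for $|t_0|_\infty\leq a$ if $a$ is small.

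Let $\chi$ be a smooth probability density on $[-1,1]^R$, and put
\begin{equation*}
g(v)=\prod_i\exp(hv_iz_i),\qquad R_j=\int\prod_ie^{v_ih^{1+k_i}V_i}\,\chi(v)\,dv=\int\prod_i\pi_j(\exp(hv_iz_i))\,\chi(v)\,dv.
\end{equation*}
We have $|g(v)|\lesssim h^{1/s}$. By \eqref{EqnRep} and Proposition \ref{PropL2},
\begin{equation}\label{EqnAlmost}
\mx{B-\pi(\sigma_\sA)R}_2\lesssim m^Ch+\int\mx{\mu_{\sA,g(v)}}_2\,\chi(v)\,dv\lesssim m^Ch^c.
\end{equation}

We now estimate $D_jU\pi_j(\sigma_\sA)R_jf(x)$. All the points involved lie within $O(h)$ of $\gamma_{t_0}(x)$ in the chart. Choose $n_0$ of the $V_i$ whose determinant is bounded below there, and fix the other variables $v_i$. The map from the $n_0$ chosen flow times to the endpoint is a uniformly smooth diffeomorphism, which depends smoothly on the starting point $u$. These flow times have a density which is smooth at scale $h^{s+1}$. Changing variables, we find
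\begin{equation*}
R_jf(\Phi(u))=\int f(\Phi(u'))k(u,u')\,du',\qquad|\nabla_uk|\lesssim h^{-(s+1)(n+1)}=h^{1-L}.
\end{equation*}
By \eqref{EqnStar}, the function $(U\pi_j(\sigma_\sA)R_jf)\circ\Phi$ has gradient $O(h^{1-L}\sM_*f(x))$ for $|u|\lesssim h^L$. The cancellation in \eqref{EqnD} then gives
\begin{equation*}
|D_jU\pi_j(\sigma_\sA)R_jf(x)|\lesssim h\,\sM_*f(x).
\end{equation*}
Together with \eqref{EqnAlmost}, this shows $\mx{B}_2\lesssim m^C2^{-cm}$.

Lemma \ref{LemRep} also gives $\mx{B}_p\lesssim(mp')^C$ for $1<p\leq2$. Interpolating between the exponents $(1+p)/2$ and $2$, we obtain
\begin{equation*}
\mx{B}_p\lesssim(mp')^C2^{-c(p-1)m}.
\end{equation*}
Average over $t_0$, sum over the $(m+1)^\nu$ choices made in Section \ref{SecAux}, and sum over $m$ in \eqref{EqnTele}. The result is $\|\sM\|_{L^p\to L^p}\lesssim(p')^C$ for $1<p\leq2$. The range $p>2$ follows by interpolation with $L^\infty$. This proves Theorem \ref{ThmMain}(a).

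\section{The operator $T$}\label{SecT}
For product dilations, \cite[Theorem 5.1]{SS13} says the following. Suppose a finite list in $\sL_P$ contains the $X_\alpha$ from which it is formed, and put $Z_i=\delta^{d_i}X_i$. Suppose that $[Z_i,Z_k]$ and $W(\delta t)$ are linear combinations of the $Z_i$ on the Carnot--Carath\'eodory balls of a fixed small radius. Suppose also that the derivatives of the coefficients, in $t$ and along the $Z_i$, are continuous and bounded, uniformly for $\delta\in[0,1]^\nu$ and for centers near $0$. Then $T$ is bounded on $L^p$ ($1<p<\infty$) when $K$ and $\psi$ have small support.

If (P) holds, add these $X_\alpha$ to the dominating list. Lemma \ref{LemCoef} then supplies the coefficients. This proves the first half of Theorem \ref{ThmMain}(b).

For the second half, suppose that (P) fails, that $\psi(0)\neq0$, and that $T$ is bounded on $L^p$ for all product kernels supported in some closed ball about $0$. Let $\sK\subset C_0^\infty(\R^N)$ be any set of functions which satisfy the product kernel estimates uniformly. Suppose $\sK$ is invariant under $K\mapsto K^{(\delta)}$ for $\delta\in(0,\infty)^\nu$, where $K^{(\delta)}(t)=\prod\delta_\mu^{N_\mu}K(\delta t)$. The uniform boundedness principle, in the Fr\'echet space of product kernels supported in the ball, gives
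\begin{equation}\label{EqnUB}
\Big|\iint g(x)f(\gamma_t(x))K(t)\,dt\,dx\Big|\leq C_\sK\|f\|_p\|g\|_{p'}
\end{equation}
for $f,g\in C_0^\infty$ and $K\in\sK$, all supported near $0$. This inequality survives changes of variables whose Jacobian is comparable to a constant. It also survives dilations of $t$ and locally uniform limits of $\gamma$. We use these operations to simplify $\gamma$, in a way that does not depend on $\sK$.

\emph{Step 1: a limit of charts.} Enumerate $\sL_P$. Since (F) holds and (P) fails, there are $x_i\to0$, $\delta^{(i)}\in(0,1]^\nu$, and $\xi_i$ such that, with $\delta=\delta^{(i)}$,
\begin{equation*}
\sum_k|\delta^{d_k}X_k(x_i)\cdot\xi_i|=1,\qquad|\delta^dX(x_i)\cdot\xi_i|\leq1/i\quad\text{for the first $i$ members $(X,d)$ of $\sL_P$.}
\end{equation*}
Add to the list $\delta^{d_k}X_k$ the fields $V_k=\kappa_i\partial_{x_k}$ ($1\leq k\leq n$), where $0<\kappa_i\leq1$ and $\kappa_i|\xi_i|\leq1/i$. Any commutator involving a $V_k$ is $O(\kappa_i)$, so Lemma \ref{LemCoef} still applies. The resulting charts at $x_i$ are $n$-dimensional, with Jacobians comparable to constants. In these charts, along a subsequence, $\gamma_{\delta t}$ and the $V_k$ converge in $C^\infty$, and $\xi_i$ converges to a non-zero covector.

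Call the limits $\gamma$ and $V_k$ again, and let $Y_\alpha$ be as in \eqref{EqnProd} for this $\gamma$. Give $Y_\alpha$ the weight $|\alpha|$ and $V_k$ the weight $1$. Let $\fn$ be the Lie algebra generated by the $V_k$ and the $Y_\alpha$ with $|\alpha|\leq s$. Let $\fp$ be the subalgebra generated by the $V_k$ and those of these $Y_\alpha$ for which $\alpha$ is pure. Then:
\begin{equation}\label{EqnSit}
\text{\eqref{EqnUB} holds, $\fn$ spans $\R^n$ at $0$, and $\fp$ does not.}
\end{equation}
In fact, commutators of weight at most $s$ already span.

\emph{Step 2: nilpotent approximation.} We use the weighted nilpotent approximation theorem \cite{BS,Sel}. Suppose the commutators of weight $\leq s'$ of finitely many vector fields $A_i$, with positive integer weights $k_i$, span at a point. Then there are coordinates centered there and dilations $\Delta_\epsilon u=(\epsilon^{r_1}u_1,\ldots,\epsilon^{r_n}u_n)$, with integers $1\leq r_k\leq s'$, such that the $\epsilon^{k_i}\Delta_\epsilon^*A_i$ converge in $C^\infty_{\mathrm{loc}}$ as $\epsilon\to0$. The limits are homogeneous polynomial vector fields whose commutators span at $0$.

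Apply this at $0$. Replace the generators by their limits, and replace $\gamma_t$ by $\lim\Delta_\epsilon^{-1}\circ\gamma_{\epsilon t}\circ\Delta_\epsilon$. Determinants which vanish at $0$ still vanish there in the limit, so \eqref{EqnSit} persists. Now \eqref{EqnUB} holds with no restriction on the supports, and $f\circ\gamma_t=\prod e^{t^\alpha Y_\alpha}f$ exactly.

The algebra $\fn$ acts nilpotently on the polynomials of weighted degree $\leq s$, and evaluation embeds $\R^n$ in the dual of that space. Orbits of connected unipotent linear groups are closed \cite[Theorem 3.1.4]{CG}. Hence a subalgebra of $\fn$ which spans at one point has $\R^n$ as an orbit, and spans everywhere. So $\fn$ spans everywhere and $\fp$ spans nowhere.

Choose a point near which, for each $k$, the commutators of weight $\leq k$ have constant rank. Take the nilpotent approximation again, at this point. The conclusions of the last two paragraphs persist. Moreover, near such a point there is a frame of commutators $E_1,\ldots,E_n$ such that each commutator of weight $k$ is a smooth combination of the $E_i$ of weight $\leq k$. In the limit the coefficients become constants. So now $\dim\fn=n$, and $\fp$ is a proper subalgebra.

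\emph{Step 3: reduction to a polynomial.} Since $\fn$ is nilpotent, $\fp+[\fn,\fn]\neq\fn$. Choose a non-zero linear form $\ell$ on $\fn$ which vanishes on $\fp+[\fn,\fn]$. Evaluation identifies $\fn$ with every tangent space, so $\ell$ is a one-form on $\R^n$. It is closed because it vanishes on $[\fn,\fn]$. Write $\ell=d\varphi$. Then
\begin{equation*}
\varphi(\gamma_t(x))=\varphi(x)+P(t),\qquad P(t)=\sum_\alpha\ell(Y_\alpha)t^\alpha.
\end{equation*}
The polynomial $P$ contains no pure powers. It is not zero, since $\ell$ cannot vanish on all the generators.

Fix a non-zero real $\zeta\in C_0^\infty(\R^n)$. Apply \eqref{EqnUB} to $f=e^{i\lambda\varphi}\,\zeta\circ\Delta_\epsilon$ and $g=\overline f$. Use $\Delta_\epsilon\circ\gamma_t=\gamma_{\epsilon t}\circ\Delta_\epsilon$, and let $\epsilon\to0$. We obtain
\begin{equation}\label{EqnOsc}
\sup_{\lambda\in\R,\ K\in\sK}\Big|\int e^{i\lambda P(t)}K(t)\,dt\Big|<\infty.
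\end{equation}
Let $d\in\N^\nu$ be a vertex of the convex hull of the degrees which occur in $P$, and let $P_d$ be the part of $P$ of degree $d$. Then $\delta^{-d}P(\delta t)\to P_d(t)$ along a suitable sequence of $\delta$. So \eqref{EqnOsc} holds for $P_d$.

Two components of $d$ are non-zero, say the first two, $d^1$ and $d^2$. Choose a derivative $\partial'$ in a coordinate of $t_1$ and a derivative $\partial''$ in a coordinate of $t_2$ with $\partial'\partial''P_d\neq0$. Then choose $\varsigma\in\partial'\partial''C_0^\infty(\R^N)$ with $\int P_d\,\varsigma\neq0$. For small $\lambda\neq0$ we have $\int e^{i\lambda P_d}\varsigma\neq0$. Put $v=(d^2,-d^1,0,\ldots,0)$ and
\begin{equation*}
K_J=\sum_{j=1}^J\varsigma^{(2^{jv})}.
\end{equation*}
The function $\varsigma$ has integral zero in $t_1$ and in $t_2$. So the $K_J$ and their dilates satisfy the product kernel estimates uniformly (\cite{NRS}, \cite[Section 3]{SS11}), and we may take them as $\sK$. Since $v\cdot d=0$,
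\begin{equation*}
\int e^{i\lambda P_d}K_J=J\int e^{i\lambda P_d}\varsigma.
\end{equation*}
This contradicts \eqref{EqnOsc}, and completes the proof of Theorem \ref{ThmMain}.

\section{When $\gamma$ is not quasi-analytic}
We turn to Theorem \ref{ThmQA}(b). In coordinates $(x,y)\in\R^2\times\R$, take $X_1=\partial_{x_1}+b(x)\partial_y$ and $X_2=\partial_{x_2}$. Then
\begin{equation*}
\gamma_t(x,y)=\big(x+(t,t^2),\ y+\Theta(x,t)\big),\qquad\Theta(x,t)=\int_0^tb(x_1+v,x_2+tv)\,dv.
\end{equation*}
Thus $\Theta$ is the integral of $b$ over a segment of slope $t$. We build $b$ from thin ``screens,'' each of which affects only the segments with slopes in a prescribed range. The formula for a screen is an instance of the classical inversion of the X-ray transform.

\begin{lemma}\label{LemScreen}
Let $Q$ be a square of side $\rho\leq1$, parallel to the axes, and let $Q'$ be the concentric square of side $\rho/2$. Let $J\geq1$ and $r_j=8^{-j-1}\rho$. There is an entire function $b$, real on $\R^2$, such that, for an absolute constant $c_0>0$,
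\begin{gather}
\big|\{(x,t)\in Q'\times[r_j,2r_j]:|\Theta(x,t)-j|\leq\tfrac12\}\big|\geq c_0r_j|Q|,\qquad1\leq j\leq J,\label{EqnScr1}\\
\int_{-\rho}^0\int_Q|\Theta(x,t)|\,dx\,\frac{dt}{|t|}\leq|Q|.\label{EqnScr2}
\end{gather}
\end{lemma}
\begin{proof}
Choose a real trigonometric polynomial $B(p)=\sum_{k\neq0}b_ke^{ikp}$ with $|B-1|\leq1/(4J)$ on $[0,2]$. Choose real $\chi_j\in C_0^\infty(r_j/2,4r_j)$ with $\chi_j=1$ on $[r_j,2r_j]$. Their supports are disjoint. Normalize the Fourier transform so that $\chi_j(t)=\int\widehat\chi_j(v)e^{itv}\,dv$, and put
\begin{equation*}
S_j(x)=\sum_kb_k|k|\,\widehat\chi_j(kx_1)e^{ikx_2}.
\end{equation*}
This function is entire, real on $\R^2$, and rapidly decreasing in $x_1$. It satisfies
\begin{equation*}
\int_\R S_j(v,p+tv)\,dv=B(p)\chi_j(t).
\end{equation*}
Let $\Sigma_j$ be the set of points of $4r_j\Z$ in the projection of $Q$ to the $x_1$-axis. For large $\Lambda$, define
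\begin{equation*}
b(x)=\sum_{j=1}^J\sum_{\sigma\in\Sigma_j}j\Lambda\,S_j\big(\Lambda(x_1-\sigma),\Lambda x_2\big).
\end{equation*}
Put $e(x_1)=\sum_{j,\sigma}(1+\Lambda|x_1-\sigma|)^{-2}$. With constants independent of $\Lambda$,
\begin{equation}\label{EqnScr3}
\Theta(x,t)=\sum_jj\chi_j(t)\sum_{\substack{\sigma\in\Sigma_j\\x_1<\sigma<x_1+t}}B\big(\Lambda(x_2+t(\sigma-x_1))\big)+O\big(e(x_1)+e(x_1+t)\big).
\end{equation}

A fixed proportion of the $x\in Q'$ satisfy $r_j/3<\sigma-x_1<2r_j/3$ for some $\sigma\in\Sigma_j$. For such $x$, and $t\in[r_j,2r_j]$, the sum in \eqref{EqnScr3} has exactly one term. The argument of $B$ is linear in $t$, with slope at least $\Lambda r_j/3$. So for large $\Lambda$ this term is within $1/4$ of $j$ for at least a quarter of these $t$. The error term tends to $0$ in measure, and \eqref{EqnScr1} follows.

For $t<0$ the sum in \eqref{EqnScr3} is empty, so $\int_Q|\Theta|\,dx\lesssim\Lambda^{-1}$. Also $\int_Q|\Theta|\,dx\lesssim|t|$, because $b$ is bounded in $L^1_{\mathrm{loc}}$. So the left side of \eqref{EqnScr2} is $O(\Lambda^{-1}\log\Lambda)$.
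\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmQA}(b)]
First take $b$ from Lemma \ref{LemScreen}, with $\rho$ small, and ignore $\psi$.

For $\sM$, let $f$ be the characteristic function of $Q\times[-1,1]$. If $|y+j|<1/2$, then \eqref{EqnScr1} gives $\int_{Q'}\sM f(x,y)\,dx\gtrsim|Q|$. Summing over $j$ and using H\"older's inequality, we get $\|\sM f\|_p^p\gtrsim J\|f\|_p^p$.

For $T$, choose $u\in C_0^\infty(Q)$ with $0\leq u\leq1$ and $|\nabla u|\lesssim1/\rho$, and with $u=1$ on the concentric square of side $3\rho/4$. Choose a real $w\in C_0^\infty(\R)$ with $\|w\|_2=1$, and let $f(x,y)=u(x)e^{iy}w(y/R)$. Then $\|f\|_p\|f\|_{p'}\approx R|Q|$, and
\begin{equation*}
\lim_{R\to\infty}\frac1R\,\mathrm{Re}\int\overline f\,Tf=\mathrm{p.v.}\int_{-\rho}^{\rho}\int u(x)u(x+(t,t^2))\cos\Theta(x,t)\,dx\,\frac{dt}{t}.
\end{equation*}
Write $\cos\Theta=1-(1-\cos\Theta)$. The term $1$ contributes $O(|Q|)$. By \eqref{EqnScr2}, so does the term $1-\cos\Theta$ for $t<0$. For $t>0$ the latter term has constant sign. Among any three consecutive integers $j$, one is at distance at least $1$ from $2\pi\Z$. So by \eqref{EqnScr1} this part has size $\gtrsim J|Q|$. Hence $\|T\|_{L^p\to L^p}\gtrsim J$ for large $J$.

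Both tests use only the values of $b$ on $Q$. They are unchanged if $b$ is replaced by $\epsilon b$ and $y$ is rescaled by $\epsilon$. Choose squares $Q_J$ which shrink to $0$ and have disjoint doubles, and let $b_J$ be given by Lemma \ref{LemScreen}. Since $C^M$ is not quasi-analytic, there are $\zeta_J\in C_0^\infty(2Q_J)$, equal to $1$ on $Q_J$, with $|\partial^\alpha\zeta_J|\leq C_{J,A}A^{|\alpha|}|\alpha|!M_{|\alpha|}$ for every $A>0$ \cite[Sections 1.3 and 1.4]{Hor}. The products $\zeta_Jb_J$ satisfy estimates of the same kind, because $b_J$ is entire. So
\begin{equation*}
b=\sum_J\epsilon_J\zeta_Jb_J
\end{equation*}
belongs to $C^M$ if the $\epsilon_J>0$ are small enough. Decreasing the $\epsilon_J$ further, we arrange that the rescaled tests take place in sets which shrink to the origin of $\R^3$, where $\psi$ is bounded away from zero. Letting $J\to\infty$ shows that $\sM$ and $T$ are unbounded.
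\end{proof}

\end{document}
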